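\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,scale=0.75,centering]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label={(\roman*)}}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ind}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\tF}{\mathtt F}
\newcommand{\gep}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}

\title[The Harris criterion for arbitrary disordered systems]{The Harris criterion for arbitrary disordered systems:\\ a capacity formula for the quenched free energy}
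\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an arbitrary measure on $\{0,1\}$-valued fields, perturbed by an i.i.d.\ environment that may have heavy tails. When the variance is finite, we prove that the quenched free energy is the logarithm of a capacity built from the correlation functions of the unperturbed system, up to multiplying the disorder intensity by a constant. The constant does not depend on the system. For a tail exponent $\gamma\in(1,2)$, the upper and lower bounds involve the $\ell^\gamma$ and $\ell^p$ capacities, for any $p<\gamma$. A truncated version of the formula gives matching bounds for every law of the environment.

We deduce a criterion for disorder relevance that requires no Markov property, scaling or symmetry. For instance, finite variance disorder is irrelevant if and only if some measure that is absolutely continuous with respect to the reference one has exponential intersection tails. In a Gaussian environment we find the optimal constant, which proves the necessity of Kahane's condition with exponent $1/2$ for multiplicative chaos.
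\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and overview of the results}

This article asks when an arbitrarily weak random field changes the behavior of a statistical mechanics system. Harris \cite{Har74} predicted that the answer can be read from the system without disorder, through a variance computation. Caravenna, Sun and Zygouras \cite{CSZ17} expressed the prediction in terms of polynomial chaos. Gomez \cite{Gom26} extended their framework to environments with infinite variance, constructed the weak disorder scaling limit of subcritical systems, and formulated a Harris criterion for heavy tails.

Proofs that the moment computation gives the right answer have so far been specific to each model. We show that, after optimization over a change of the reference measure, it gives the right answer for every system in this framework. It also determines the quenched free energy, up to a constant factor in the disorder intensity.

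\subsection{Setting and notation}

\subsubsection{The reference model}
Let $\Omega$ be a finite set. We identify a field in $\{0,1\}^\Omega$ with a subset $\sigma\subset\Omega$. The \emph{reference model} is a non-zero finite measure $\mu$ on these subsets, with total mass $|\mu|$. We do not normalize $\mu$, so that it can carry the other parameters of the model. The \emph{correlation functions} of a finite measure $\pi$ are
\[
\psi_\pi(A):=\pi(\{\sigma:\ A\subset\sigma\}),\qquad A\subset\Omega .
\]

\begin{example}[\bf Pinning model]\label{ex:pin}
Here $\sigma$ is the set of points of a renewal process in $\{1,\dots,N\}$, and $\mu$ is its law multiplied by $e^{h|\sigma|}$.
\end{example}

\begin{example}[\bf Directed polymer]\label{ex:pol}
Here $\mu$ is the law of the graph $\{(n,S_n)\}_{1\le n\le N}$ of a finite range random walk.
\end{example}

\begin{example}[\bf Connected sets]\label{ex:con}
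Here $\mu$ is a measure on connected subsets of $\bbZ^d$ of size $n$ containing the origin, such as self-avoiding walks, lattice trees or lattice animals. There is no time direction.
\end{example}

\subsubsection{The disorder}
Let $(\omega_x)_{x\in\Omega}$ be i.i.d.\ centered random variables, not a.s.\ zero, with $\omega_x\ge-1$. Their law is $\bbP$, and $\omega$ also denotes a generic one among them. For $\beta\in[0,1]$, the partition function is, as in \cite{Gom26},
\begin{equation}\label{eq:Z}
Z^\mu_\beta:=\sum_\sigma\mu(\sigma)W^\beta_\sigma
=\sum_{A\subset\Omega}\beta^{|A|}\psi_\mu(A)\prod_{x\in A}\omega_x,
\qquad W^\beta_\sigma:=\prod_{x\in\sigma}(1+\beta\omega_x).
\end{equation}
The \emph{quenched free energy} is $\bbE\log Z^\mu_\beta$. By Jensen's inequality it is at most the annealed one, $\log|\mu|$. We write $\|X\|_s=\bbE[|X|^s]^{1/s}$ for all $s>0$, and $p'=p/(p-1)$.

\subsection{The moment heuristic}
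For $p\in(1,2]$ and $\beta\ge0$, set
\[
\|\pi\|_{p,\beta}:=\Big(\sum_{A}\beta^{p|A|}\psi_\pi(A)^p\Big)^{1/p}.
\]
This is the $\ell^p$ norm of the coefficients of the chaos \eqref{eq:Z}. For $p=2$ it is a two-replica partition function:
\begin{equation}\label{eq:replica}
\|\pi\|_{2,\beta}^2=\sum_{\sigma,\sigma'}\pi(\sigma)\pi(\sigma')(1+\beta^2)^{|\sigma\cap\sigma'|}.
\end{equation}
Harris' heuristic says that disorder matters when $\|\mu\|_{2,\beta}$ is much larger than $|\mu|$. If $\bbP(\omega>v)\asymp v^{-\gamma}$ with $\gamma\in(1,2)$, one takes $p=\gamma$ instead. For a critical system in dimension $d$ with correlation length exponent $\nu$, power counting then predicts \cite[\S1.5]{Gom26} that
\begin{equation}\label{eq:harris}
\text{disorder is relevant if }d\nu<\frac{\gamma}{\gamma-1},\quad\text{and irrelevant if }d\nu>\frac{\gamma}{\gamma-1}.
\end{equation}

Neither form of the prediction holds for all systems. The norm can be made huge by giving a tiny weight to $\sigma=\Omega$, which barely affects the free energy. Exponents can also mislead: the range of the simple random walk is thin in high dimension, yet disorder is relevant for it in every dimension \cite{BP13}.

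\subsection{The main results in brief}
We correct the heuristic by allowing a reweighting of $\mu$. Define the \emph{capacity}
\begin{equation}\label{eq:cap}
\Capa_p(\mu,\beta):=\sup_{f\ge0}\ \frac{\big(\int f\,\dd\mu\big)^2}{\|f^2\mu\|_{p,\beta}},
\end{equation}
where $f$ is a function of $\sigma$ that is not $\mu$-a.e.\ zero. The capacity does not involve the disorder. It is non-increasing in $\beta$ and equals $|\mu|$ at $\beta=0$.

\begin{theorem}\label{thm:intro}
Assume that $\omega$ has finite variance. There are constants $c,C>0$, depending only on the law of $\omega$, such that for all $\Omega$, all $\mu$ and all $\beta\in[0,\frac13]$,
\[
\log\Capa_2(\mu,C\beta)\ \le\ \bbE\log Z^\mu_\beta\ \le\ \log\Capa_2(\mu,c\beta).
\]
\end{theorem}

There is no additive error and no prefactor. The bounds therefore pass to any thermodynamic limit, and they locate a quenched critical curve up to a constant factor in $\beta$. The upper bound is the main point. It says that whenever the second moment method fails for every reweighting of $\mu$, disorder really does lower the free energy.

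Section~\ref{sec:results} gives the versions for heavy tails, for arbitrary laws and for infinite systems, as well as the optimal constant for Gaussian disorder. In Section~\ref{sec:appli} we prove \eqref{eq:harris} under scaling assumptions on the reference model alone. We also show that, in the plane, disorder lowers the free energy of every ensemble of connected sets.

\subsection{Disorder relevance: earlier work}
Moment methods have long been used to prove irrelevance, see \cite{Kah85,Bol89,Ale08,Ton08} and, for a refinement by size-biasing, \cite{Bir04}. The converse is harder. On trees it is classical, and it is related to capacities \cite{KP76,Lyo92}. For Examples~\ref{ex:pin} and~\ref{ex:pol} it has been proved by combining fractional moments, coarse-graining and a change of measure designed for the model. We refer to \cite{DGLT09,GLT10,Lac10,BL18} for light tails and to \cite{LS17,Lac17,Viv21} for heavy tails. For the directed polymer on $\bbZ^2$, the free energy is now known to be comparable to the growth rate of the second moment \cite{BCT25,BN26}. On their own models, several of these results are more precise than ours.

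For general reference measures, \cite{CSZ17,Gom26} give sufficient conditions for a disordered scaling limit, and \cite[Theorem~2.10]{Gom26} gives a sufficient condition for $Z\to0$. In the Gaussian case, Shamov \cite{Sha16} showed that non-degeneracy forces polynomial moments for the overlap, after an equivalent change of measure. The same problem appears in statistics as the detection of a planted structure, where the second moment is the standard tool for lower bounds \cite{ABDL10}. We do not know of an earlier two-sided result for arbitrary $\mu$.

\section{Main results: the free energy as a capacity}\label{sec:results}

\subsection{Finite systems}
The capacity has a dual form, which is the convenient one for proving relevance. A \emph{test function} is a family $\varphi=(\varphi(A))_{A\subset\Omega}$ of non-negative numbers with $\sum_A\varphi(A)^{p'}\le1$. Its \emph{potential} is
\[
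U^\beta_\varphi(\sigma):=\sum_{A\subset\sigma}\beta^{|A|}\varphi(A).
\]

\begin{proposition}[Duality]\label{prop:dual}
We have
\[
\Capa_p(\mu,\beta)=\min_\varphi\ \sum_\sigma\frac{\mu(\sigma)}{U^\beta_\varphi(\sigma)} .
\]
If $\beta\le1$, the minimum is attained at a test function that is non-increasing for inclusion.
\end{proposition}

We measure the upper tail of the disorder by
\[
\kappa_p:=\inf_{0<u\le1}u^{1-p}\,\bbE\big[\omega_+\min(1,u\omega_+)\big]\in[0,1].
\]
We always have $\kappa_2>0$. For $p<2$, we have $\kappa_p>0$ as soon as $\liminf_{v\to\infty}v^p\,\bbP(\omega>v)>0$.

\begin{theorem}[Capacity formula]\label{thm:main}
Let $p\in(1,2]$. The following hold for all $\Omega$ and $\mu$.
\begin{enumerate}
\item If $\bbE|\omega|^p<\infty$ and $\beta\le\frac{p-1}{2p-1}$, then
\[
\bbE\log Z^\mu_\beta\ge\log\Capa_p(\mu,C\beta),\qquad C=\tfrac{2p-1}{p-1}\big(2\,\bbE|\omega|^p\big)^{1/p}.
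\]
\item If $\kappa_p>0$ and $\beta\le1$, then
\[
\bbE\log Z^\mu_\beta\le\log\Capa_p(\mu,c\beta),\qquad c=\tfrac1{24}\,\bbP(\omega\le0)\big((1-2^{1-p})\kappa_p\big)^{1/p}.
\]
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:intro} is the case $p=2$. If $\bbP(\omega>v)\asymp v^{-\gamma}$ with $\gamma\in(1,2)$, then (ii) applies with $p=\gamma$ and (i) applies with every $p<\gamma$.

This small loss in the exponent disappears if the reweighting may depend on the disorder \emph{along the configuration}. Call $f=(f_\sigma)$ \emph{local} if each $f_\sigma$ is a bounded non-negative function of $(\omega_x)_{x\in\sigma}$. Set $Z_\beta(f)=\sum_\sigma\mu(\sigma)f_\sigma W^\beta_\sigma$ and
\[
\Capa^{\omega}(\mu,\beta):=\sup_{f\text{ local}}\frac{\bbE[Z_\beta(f)]^2}{\|Z_\beta(f^2)\|_2},
\]
with $0/0=0$. This is still a two-replica quantity: two terms of $Z_\beta(f^2)$ are correlated only through the disorder on $\sigma\cap\sigma'$.

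\begin{theorem}[Arbitrary disorder]\label{thm:general}
Let $m=\bbE[\omega_+]$. For all $\Omega$, all $\mu$ and all $\beta\le\frac13$,
\[
\log\Capa^\omega(\mu,3\beta)\le\bbE\log Z^\mu_\beta\le\log\Capa^\omega(\mu,m\beta/12).
\]
\end{theorem}

\subsection{Infinite systems and disorder relevance}
Let now $\Omega$ be countable, let $\mu$ be a probability measure on its subsets, and let finite sets $\Omega_n$ increase to $\Omega$. The partition functions $Z_{\beta,n}$ of the field $\sigma\cap\Omega_n$ form a non-negative martingale. We say that disorder is \emph{irrelevant} if, for some $\beta>0$, its limit is positive with positive probability. Otherwise disorder is \emph{relevant}. In the definition of $\|\pi\|_{p,\beta}$ the sum now runs over finite sets. Consider the condition
\begin{equation}\tag{$\ast_p$}
\|\pi\|_{p,\beta}<\infty\quad\text{for some }\beta>0\text{ and some probability measure }\pi\ll\mu .
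\end{equation}

\begin{theorem}[Harris criterion for arbitrary systems]\label{thm:infinite}\leavevmode
\begin{enumerate}
\item If $\omega$ has finite variance, disorder is irrelevant if and only if there are a probability measure $\pi\ll\mu$ and an $\gep>0$ such that
\[
\iint e^{\gep|\sigma\cap\sigma'|}\,\pi(\dd\sigma)\pi(\dd\sigma')<\infty .
\]
\item Let $\gamma_c(\mu)$ be the infimum of the $p\in(1,2]$ for which $(\ast_p)$ holds, with $\inf\emptyset=\infty$. Assume that $\bbP(\omega>v)=v^{-\gamma+o(1)}$ with $\gamma\in(1,2)$. Then disorder is relevant if $\gamma<\gamma_c(\mu)$, and irrelevant if $\gamma>\gamma_c(\mu)$.
\end{enumerate}
\end{theorem}

The property in (i) is that of \emph{exponential intersection tails}. Benjamini, Pemantle and Peres \cite{BPP98} used it as a sufficient condition in percolation.

\subsection{Gaussian disorder: the optimal constant}
Let $g=(g_k)_{k\ge1}$ be i.i.d.\ standard Gaussian variables, and let $\mu$ be a probability measure on real sequences. Write $\langle x,y\rangle_n=\sum_{k\le n}x_ky_k$ and
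\[
Z_n(g):=\int\exp\big(\langle x,g\rangle_n-\tfrac12\langle x,x\rangle_n\big)\,\mu(\dd x).
\]
This martingale defines the total mass of a general Gaussian multiplicative chaos \cite{Kah85,Sha16}. Disordered systems correspond to $x=\beta\Ind_\sigma$.

\begin{theorem}\label{thm:kahane}
If $(Z_n(g))_{n\ge1}$ is uniformly integrable, there is a probability measure $\pi$ equivalent to $\mu$ such that
\begin{equation}\label{eq:kahane}
\sup_n\iint\exp\big(\tfrac12\langle x,x'\rangle_n\big)\,\pi(\dd x)\pi(\dd x')<\infty .
\end{equation}
The constant $\frac12$ cannot be increased.
\end{theorem}

Condition \eqref{eq:kahane} with $1$ in place of $\frac12$ is the classical sufficient condition. The second moment method, optimized over equivalent measures, therefore always finds the critical value of $\beta$ within a factor $\sqrt2$. The necessity of \eqref{eq:kahane} is a conjecture that goes back to Kahane \cite{Kah85}, see also \cite{Sha16}. We are not aware of an earlier proof with any positive constant.

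\subsection{Further comments}

\subsubsection*{Comparison of environments}
Take two disorder laws with finite variance. By Theorem~\ref{thm:intro}, the free energy of any system for the first law at intensity $\beta$ is at most its free energy for the second law at intensity $c\beta$. In particular, any such disorder is equivalent to coin flips.

\subsubsection*{What is not proved}
Since $\beta$ is only determined up to a constant, our results do not give the critical exponents of a system with relevant disorder. We also do not claim that Theorem~\ref{thm:main}-(i) holds with $p=\gamma$ for a pure power tail. Logarithmic corrections already occur for double stable integrals \cite{RW86}. Matching bounds in that case are those of Theorem~\ref{thm:general}, which are less explicit.

\subsubsection*{The idea behind the upper bound}
Size-biasing turns the environment into a noisy observation of a planted configuration $\sigma$. We plant $\sigma$ at intensity $2t$, but evaluate the partition function at intensity $t$. The surplus multiplies the partition function by a polynomial with \emph{non-negative} coefficients, namely the posterior correlation functions of $\sigma$. No cancellation can occur, so no variance estimate is needed. H\"older's inequality and Bayes' formula then replace the posterior correlations by an arbitrary test function.

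Size-biasing is classical \cite{KP76,Bir04}. The use of Bayes' formula in a planted model is in the spirit of the proof of the spread lemma in \cite{MNSZ22}. The lower bound combines standard moment estimates with the reverse hypercontractivity of Mossel, Oleszkiewicz and Sen \cite{MOS13}.

\subsection{Plan of the article}
Section~\ref{sec:appli} states three applications. Section~\ref{sec:lower} proves the lower bounds and the duality. Section~\ref{sec:upper}, which is the core of the article, proves the upper bounds and Theorem~\ref{thm:infinite}. The applications are proved in Section~\ref{sec:proofappli}, and Theorem~\ref{thm:kahane} in Section~\ref{sec:gauss}.

\section{Applications to statistical mechanics models}\label{sec:appli}

Below, $|x|$ is the supremum norm on $\bbZ^d$.

\subsection{Critical systems and the exponent criterion}
For each $L$, let $\mu_L$ be a finite measure on subsets of $\{1,\dots,L\}^d$. Set
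\[
\mu_{L,h}:=e^{h|\sigma|}\mu_L,\qquad
\tF(\beta,h):=\limsup_{L\to\infty}L^{-d}\,\bbE\log Z_\beta^{\mu_{L,h}} .
\]
We assume that the limit exists at $\beta=0$, and that $h=0$ is a critical point of the reference model in the following sense. There is an exponent $\nu>1/d$ such that, with $\xi=h^{-\nu}$ and $\lambda=d-1/\nu$, the following hold for small $h>0$.
\begin{enumerate}[label=(H\arabic*)]
\item $\tF(0,0)=0$ and $\tF(0,h)\asymp\xi^{-d}$.
\item There is a constant $C$ such that, as $L\to\infty$ and uniformly in $A$,
\[
\frac{\psi_{\mu_{L,h}}(A)}{|\mu_{L,h}|}\le e^{o(L^d)}\,C^{|A|}\max_{\mathcal F}\ \xi^{-\lambda r(\mathcal F)}\prod_{\{x,y\}\in\mathcal F}|x-y|^{-\lambda}.
\]
The maximum is over forests $\mathcal F$ with vertex set $A$, and $r(\mathcal F)$ is the number of trees.
\end{enumerate}
The first assumption is hyperscaling. The second says that $\sigma$ has codimension $\lambda$ up to the correlation length $\xi$, and density $\xi^{-\lambda}$ beyond it.

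\begin{theorem}\label{thm:exponents}
Assume (H1) and (H2). Assume either that $\bbP(\omega>v)\asymp v^{-\gamma}$ with $\gamma\in(1,2)$, or that $\omega$ has finite variance, in which case set $\gamma=2$.
\begin{enumerate}
\item If $d\nu>\gamma'$ and $\beta$ is small, then $\tF(\beta,h)\sim\tF(0,h)$ as $h\downarrow0$.
\item If $d\nu<\gamma'$, set $\theta=\gamma'/(\gamma'-d\nu)$. There are $c,C>0$ such that, for small $\beta,h>0$,
\[
\frac{\tF(\beta,h)}{\tF(0,h)}\le C\Big(\frac h{\beta^\theta}\Big)^{\gamma'-d\nu},
\qquad\text{and}\qquad
\frac{\tF(\beta,h)}{\tF(0,h)}\ge c\quad\text{if }h\ge C\beta^\theta .
\]
\end{enumerate}
\end{theorem}

This is the criterion \eqref{eq:harris} for the free energy, together with the exact order $\beta^\theta$ of the window in which disorder is felt. In Example~\ref{ex:pin}, with a renewal exponent $\alpha\in(0,1)$, one has $d=1$ and $\nu=1/\alpha$. Then $\theta$ is the exponent found by Lacoin and Sohier \cite{LS17}. The theorem shows that the renewal structure is not needed.

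\subsection{Connected sets}
Two sites of $\bbZ^d$ are adjacent if $|x-y|=1$.

\begin{theorem}\label{thm:connected}
Let $d\ge2$ and $p=d/(d-1)$. Assume that $\kappa_p>0$, which is automatic for $d=2$. There is a constant $C$ such that, for all $\beta\in(0,1]$, all $n\ge\exp(C\beta^{-2p})$ and every measure $\mu$ as in Example~\ref{ex:con},
\[
\bbE\log Z^\mu_\beta\le\log|\mu|-n\exp(-C\beta^{-2p}).
\]
\end{theorem}

Thus quenched and annealed growth constants differ at every disorder intensity. This holds in the plane for all disorder laws, and in dimension $d$ for tail exponents $\gamma\le d/(d-1)$, marginal value included. For planar self-avoiding walks, the strict inequality is due to Lacoin \cite{Lac14}.

\subsection{Positivity of continuum partition functions}
The convergence of Gibbs measures in \cite[Theorem~2.7]{Gom26} is conditional on the positivity of the limiting partition function, which is left open there in general. Reverse hypercontractivity removes this condition.

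\begin{proposition}\label{prop:positive}
Under the assumptions of \cite[Theorem~2.6]{Gom26}, with $\beta_\delta\to0$, the continuum partition function is almost surely positive.
\end{proposition}

\section{Moment estimates for chaos: the lower bounds}\label{sec:lower}

We drop $\mu$ from the notation $Z^\mu_\beta$.

\subsection{Two inequalities}

\begin{lemma}\label{lem:Lp}
For every finite measure $\pi$ we have $\|Z^\pi_\beta\|_p\le\|\pi\|_{p,C_0\beta}$, where $C_0=(2\bbE|\omega|^p)^{1/p}$.
\end{lemma}

\begin{proof}
For $p\in(1,2]$ we have $|a+b|^p\le|a|^p+p\,\mathrm{sgn}(a)|a|^{p-1}b+2|b|^p$. Hence, if $(R_0,R_1)$ is independent of $\omega_x$,
\[
\bbE|R_0+\beta\omega_xR_1|^p\le\bbE|R_0|^p+(C_0\beta)^p\,\bbE|R_1|^p.
\]
Apply this to the polynomial \eqref{eq:Z}, one variable at a time.
\end{proof}

The next lemma is a special case of reverse hypercontractivity \cite{MOS13}. We include a proof.

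\begin{lemma}\label{lem:rev}
For $s\in(0,1)$ and $\beta\le1$ we have $\bbE\log Z_{(1-s)\beta}\ge\log\|Z_\beta\|_s$.
\end{lemma}

\begin{proof}
Let $\rho=1-s$ and $T_xR=\rho R+s\,\bbE_xR$, where $\bbE_x$ averages over $\omega_x$. Then $Z_{\rho\beta}=(\prod_xT_x)Z_\beta$. We show that $\bbE\log(\prod_xT_x)R\ge\log\|R\|_s$ for every integrable $R\ge0$.

Consider first a single variable, and assume by homogeneity that $\bbE R=1$. The function
\[
k(v)=\log(s+\rho v)-\frac{v^s-1}s+s(v-1)
\]
vanishes at $1$, and $k'(v)=\rho(s+\rho v)^{-1}+s-v^{-\rho}$. We use the weighted inequality between arithmetic and geometric means. For $v\ge1$ it gives $\rho(s+\rho v)^{-1}+s\ge(s+\rho v)^{-\rho}\ge v^{-\rho}$. For $v\le1$ it gives $\rho(s+\rho v)^{-1}+s\le\rho v^{-\rho}+s\le v^{-\rho}$. Hence $k\ge0$, and
\[
\bbE\log(s+\rho R)\ge(\bbE R^s-1)/s\ge\log\|R\|_s.
\]

For several variables, let $T'=\prod_{y\ne x}T_y$. The one-variable case and the concavity of $R\mapsto(\bbE_xR^s)^{1/s}$ give
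\[
\bbE_x\log T_xT'R\ge\log\big(\bbE_x(T'R)^s\big)^{1/s}\ge\log T'\big[(\bbE_xR^s)^{1/s}\big].
\]
We conclude by induction on the number of variables.
\end{proof}

\subsection{Proof of the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:general}}
Let $s=p/(2p-1)$, so that $\frac1{2s}+\frac1{2p}=1$. For a local $f$, the Cauchy--Schwarz inequality gives $Z_\beta(f)\le Z_\beta^{1/2}Z_\beta(f^2)^{1/2}$. By H\"older's inequality and Lemma~\ref{lem:rev},
\[
\bbE\log Z_{(1-s)\beta}\ge\log\|Z_\beta\|_s\ge\log\frac{\bbE[Z_\beta(f)]^2}{\|Z_\beta(f^2)\|_p}.
\]
For $p=2$ we have $1-s=\frac13$, and this is the lower bound of Theorem~\ref{thm:general}. If $f$ does not depend on $\omega$, the numerator is $(\int f\,\dd\mu)^2$, and Lemma~\ref{lem:Lp} bounds the denominator by $\|f^2\mu\|_{p,C_0\beta}$. Since $1-s=\frac{p-1}{2p-1}$, this gives Theorem~\ref{thm:main}-(i). \qed

\subsection{Proof of Proposition~\ref{prop:dual}}
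For a test function $\varphi$ and a finite measure $\pi$, H\"older's inequality gives
\begin{equation}\label{eq:pairing}
\int U^\beta_\varphi\,\dd\pi=\sum_A\beta^{|A|}\psi_\pi(A)\varphi(A)\le\|\pi\|_{p,\beta}.
\end{equation}
By Cauchy--Schwarz, $(\int f\,\dd\mu)^2\le\|f^2\mu\|_{p,\beta}\int(U^\beta_\varphi)^{-1}\dd\mu$. This proves one inequality.

For the other, optimizing over multiples of $f$ shows that
\[
\Capa_p(\mu,\beta)=\sup_{f\ge0}\Big\{2\int f\,\dd\mu-\|f^2\mu\|_{p,\beta}\Big\}.
\]
The supremum is attained, since $\|f^2\mu\|_{p,\beta}\ge\int f^2\dd\mu$. A maximizer $f$ is positive on the support of $\mu$, because the partial derivative at $f(\sigma)=0$ equals $2\mu(\sigma)$. Put $\pi=f^2\mu$ and
\[
\varphi(A)=\big(\beta^{|A|}\psi_\pi(A)/\|\pi\|_{p,\beta}\big)^{p-1}.
\]
This is a test function that achieves equality in \eqref{eq:pairing}, and it is non-increasing if $\beta\le1$. The first order condition reads $fU^\beta_\varphi=1$ on the support of $\mu$. Hence $\|\pi\|_{p,\beta}=\int f\,\dd\mu$, and $\Capa_p(\mu,\beta)=\int f\,\dd\mu=\int(U^\beta_\varphi)^{-1}\dd\mu$. \qed

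\section{Planting at two intensities: the upper bounds}\label{sec:upper}

We may assume that $\beta>0$ and $\bbE\log Z_\beta>-\infty$. For a probability measure $P$ and a finite measure $Q$, let $H(P|Q)=\int\log\frac{\dd P}{\dd Q}\,\dd P$. We write $P[R]$ for the integral of $R$. We shall use the following consequence of Jensen's inequality, valid for $R\ge0$:
\begin{equation}\label{eq:DV}
P[\log R]\le H(P|Q)+\log Q[R].
\end{equation}

\subsection{The planted model}
Define two probability measures on pairs $(\sigma,\omega)$:
\[
\bP(\sigma,\dd\omega)=\frac{\mu(\sigma)W^\beta_\sigma}{Z_\beta}\,\bbP(\dd\omega),
\qquad
\bQ(\sigma,\dd\omega)=\bar\pi(\sigma)W^\beta_\sigma\,\bbP(\dd\omega).
\]
Here $\bar\pi$ is the law of $\sigma$ under $\bP$, that is, the averaged Gibbs measure. It is also the law of $\sigma$ under $\bQ$. Since $\dd\bP/\dd\bQ=\mu(\sigma)/(\bar\pi(\sigma)Z_\beta)$, we have
\begin{equation}\label{eq:identity}
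\bbE\log Z_\beta=-H(\bar\pi|\mu)-K,\qquad K:=H(\bP|\bQ)\in[0,\infty).
\end{equation}

Let $\vartheta$ be the law of $\omega_+$, and set
\[
t=\beta/6,\qquad q=\bbP(\omega\le0),\qquad m=\bbE[\omega_+]=\bbE[\omega_-],\qquad b=m/q\le1 .
\]
We extend $\bP$ and $\bQ$ by the same two random operations, performed independently at each site.
\begin{enumerate}[label=(\alph*)]
\item With probability $\frac13$, set $Y_x=(\omega_x)_+$. Otherwise let $Y_x$ be a fresh sample from $\vartheta$.
\item \emph{Mark} each $x\in\sigma$ with probability $tY_x/(1+2tY_x)$.
\end{enumerate}
Let $M\subset\sigma$ be the set of marked sites, and put
\[
X_x=Y_x\Ind_{\{x\notin M\}},\qquad\cE=\{x:X_x=0\}.
\]

Under $\bP$, the field $Y$ has law $\vartheta^{\otimes\Omega}$. Under $\bQ(\,\cdot\,|\sigma)$ the sites are independent. For $x\notin\sigma$, the variable $X_x=Y_x$ has law $\vartheta$. For $x\in\sigma$, the law of $Y_x$ on $(0,\infty)$ is $(1+2ty)\vartheta(\dd y)$. Therefore
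\begin{equation}\label{eq:marks}
\bQ(x\in M,\,Y_x\in\dd y\,|\,\sigma)=ty\,\vartheta(\dd y),
\end{equation}
and $X_x$ has law $w\vartheta$, where $w(y)=1+ty$ for $y>0$ and $w(0)=1-tb$. In words, $\sigma$ is planted at intensity $2t$ in $Y$ and at intensity $t$ in $X$. We record two consequences.
\begin{enumerate}[label=(Q\arabic*)]
\item Under $\bQ(\,\cdot\,|\sigma)$, the events $\{x\in\cE\}$ are independent, with probabilities in $[q/2,q]$.
\item Under $\bQ(\,\cdot\,|\sigma,X)$, only sites of $\sigma\cap\cE$ can be marked. Independently, each of them is marked with $Y_x\in\dd y$ with probability $\frac{ty}{(1-tb)q}\vartheta(\dd y)$.
\end{enumerate}

Define the posterior correlation functions and the associated polynomial by
\[
\Psi(A):=\bQ(A\subset\sigma\,|\,X),\qquad
B:=\sum_{A\subset M}\Psi(A)\prod_{x\in A}\zeta_x,\qquad
\zeta_x:=\frac{tY_x}{1-tb}\Ind_{\{x\in M\}} .
\]
Since $w>0$, we have $\Psi(A)>0$ whenever $A\subset\sigma$ and $\bar\pi(\sigma)>0$.

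\begin{lemma}\label{lem:plant}\leavevmode
\begin{enumerate}
\item If $R\ge0$ is a function of $(\sigma,Y,M)$ with $\bQ[R]\le1$, then $\bP[\log R]\le K/3$.
\item We have $\bP[\log B]\le K/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:DV}, it suffices to show that
\begin{equation}\label{eq:shearer}
H\big(\bP_{(\sigma,Y,M)}\,\big|\,\bQ_{(\sigma,Y,M)}\big)\le K/3,
\end{equation}
where the subscript denotes the marginal law. This is Shearer's argument. Order the sites. By the chain rule, $K=\sum_xK_x$, where $K_x$ is the mean relative entropy of the conditional law of $\omega_x$, given $\sigma$ and the preceding variables. Recall that $\bQ(\,\cdot\,|\sigma)$ is a product measure. By convexity, for any $I\subset\Omega$, the marginals of $(\sigma,(\omega_x)_{x\in I})$ have relative entropy at most $\sum_{x\in I}K_x$.

Take for $I$ the set of sites whose value is used in (a). It is independent of $(\sigma,\omega)$ and contains each site with probability $\frac13$. Under both measures, $(\sigma,Y,M)$ is obtained from $(\sigma,I,(\omega_x)_{x\in I})$ by the same Markov kernel. This gives \eqref{eq:shearer}.

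(ii) Let $G(y)=\sum_{\sigma'}\bar\pi(\sigma')\prod_{x\in\sigma'}w(y_x)$. This is the density of $X$ under $\bQ$ with respect to $\vartheta^{\otimes\Omega}$. The fields $X$ and $Y$ differ only on $M$, where $w(Y_x)/w(X_x)\ge1+\zeta_x$. By Bayes' formula,
\[
\frac{G(Y)}{G(X)}\ge\sum_{\sigma'}\bQ(\sigma=\sigma'\,|\,X)\prod_{x\in M\cap\sigma'}(1+\zeta_x)=B .
\]
Under $\bP$ the field $Y$ has law $\vartheta^{\otimes\Omega}$, so $\bP[\log G(Y)]\le\log\bP[G(Y)]=0$. Moreover $\bQ[1/G(X)]=1$, so $\bP[-\log G(X)]\le K/3$ by (i).
\end{proof}

\subsection{Negative moments of positive polynomials}

\begin{lemma}\label{lem:neg}
Let $\alpha\in(0,1]$ and $\gep>0$. Let $(\eta_x)_{x\in S}$ be finitely many independent non-negative variables such that
\begin{equation}\label{eq:twopoint}
\mathrm E\big[(1+u\eta_x)^{-\alpha}\big]\le(1+\gep u^\alpha)^{-1}\qquad\text{for all }u\in[0,1].
\end{equation}
Let $(c_A)_{A\subset S}$ be non-negative and non-increasing for inclusion, with $c_\emptyset>0$. Then
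\[
\mathrm E\Big[\Big(\sum_{A\subset S}c_A\prod_{x\in A}\eta_x\Big)^{-\alpha}\Big]\le\Big(\sum_{A\subset S}\gep^{|A|}c_A^\alpha\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
The harmonic mean $N(R)=1/\mathrm E[1/R]$ is concave and homogeneous, hence superadditive. Fix $x\in S$, and write the polynomial as $R=R_0+\eta_xR_1$, where $R_0$ and $R_1$ do not involve $\eta_x$. Since the coefficients are non-increasing, $R_1\le R_0$. We may thus integrate over $\eta_x$ using \eqref{eq:twopoint} with $u=R_1/R_0$, which gives
\[
N(R^\alpha)\ge N(R_0^\alpha+\gep R_1^\alpha)\ge N(R_0^\alpha)+\gep N(R_1^\alpha).
\]
The polynomial $R_0$ satisfies the assumptions on $S\setminus\{x\}$, and so does $R_1$ unless it is zero. We conclude by induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}-(ii)}
Set $\alpha=p-1$ and $\gep=(1-2^{-\alpha})\kappa_pt^p\le1$, so that $c\beta=\frac q4\gep^{1/p}$. Let $\varphi$ be a non-zero, non-increasing test function, and let $U=U^{c\beta}_\varphi(\sigma)$. We claim that
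\begin{equation}\label{eq:claim}
\bP[\log U]\le K .
\end{equation}
Granting this, \eqref{eq:identity} and \eqref{eq:DV} give
\[
\bbE\log Z_\beta\le-H(\bar\pi|\mu)-\bar\pi[\log U]\le\log\sum_\sigma\frac{\mu(\sigma)}{U^{c\beta}_\varphi(\sigma)},
\]
and the theorem follows from Proposition~\ref{prop:dual}.

To prove \eqref{eq:claim}, introduce
\[
V=\sum_{A\subset\sigma\cap\cE}\gep^{|A|/p}\varphi(A),\qquad
V_1=\sum_{A\subset\sigma\cap\cE}\gep^{|A|}\Psi(A)^{\alpha},\qquad
V_2=\sum_{A\subset\sigma}\frac{\varphi(A)^{p'}}{\Psi(A)} .
\]
By H\"older's inequality, $V\le V_1^{1/p}V_2^{1/p'}$. Since $\alpha/p=1/p'$, it follows that
\begin{equation}\label{eq:split}
\log U\le\log\frac UV+\frac1p\log\frac{V_1}{B^\alpha}+\frac1{p'}\log V_2+\frac1{p'}\log B .
\end{equation}
We check that $U/V$, $V_1/B^\alpha$ and $V_2$ have mean at most one under $\bQ$.

\subsubsection*{The first term}
Condition on $\sigma$, and take $\eta_x=\Ind_{\{x\in\cE\}}$. By (Q1), for $u\le1$,
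\[
\bQ\big[(1+u\eta_x)^{-1}\,\big|\,\sigma\big]\le1-\frac q2\cdot\frac u{1+u}\le\Big(1+\frac q4u\Big)^{-1}.
\]
Lemma~\ref{lem:neg}, with exponent $1$ and coefficients $\gep^{|A|/p}\varphi(A)$, gives $\bQ[1/V\,|\,\sigma]\le1/U$.

\subsubsection*{The second term}
Condition on $(\sigma,X)$, and take $\eta_x=\zeta_x$ for $x\in\sigma\cap\cE$. By concavity, $1-(1+v)^{-\alpha}\ge(1-2^{-\alpha})\min(1,v)$ for $v\ge0$. Hence, by (Q2) and the definition of $\kappa_p$, for $u\le1$,
\[
1-\bQ\big[(1+u\zeta_x)^{-\alpha}\,\big|\,\sigma,X\big]\ge(1-2^{-\alpha})\int\min(1,uty)\,ty\,\vartheta(\dd y)\ge\gep u^\alpha .
\]
This implies \eqref{eq:twopoint}. Lemma~\ref{lem:neg}, with coefficients $\Psi(A)$, gives $\bQ[B^{-\alpha}\,|\,\sigma,X]\le1/V_1$.

\subsubsection*{The third term}
By the definition of $\Psi$, we have $\bQ[V_2\,|\,X]\le\sum_A\varphi(A)^{p'}\le1$.

\medskip
By Lemma~\ref{lem:plant}, each of the four logarithms on the right of \eqref{eq:split} has mean at most $K/3$ under $\bP$. Their coefficients add up to $2+1/p'\le3$. This proves \eqref{eq:claim}. \qed

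\subsection{Proof of the upper bound in Theorem~\ref{thm:general}}
We now let the test function depend on the values at the marked sites. Let $\vartheta_+$ be the restriction of $\vartheta$ to $(0,\infty)$, and consider the Hilbert space
\[
\mathcal H=\bigoplus_{A\subset\Omega}L^2(\vartheta_+^{\otimes A}).
\]
Let $\mathcal K$ be the set of non-negative elements of its unit ball. For $\phi=(\phi_A)\in\mathcal K$, put $U_\phi=\sum_{A\subset M}\phi_A(Y_A)$, where $Y_A=(Y_x)_{x\in A}$. Finally, let $\hat\mu$ be the measure on triples $(\sigma,M,Y_M)$ with first marginal $\mu$ and with independent marks as in \eqref{eq:marks}.

\subsubsection*{Step 1: the dual bound}
By Cauchy--Schwarz, $U_\phi^2\le BB'$, where
\[
B'=\sum_{A\subset M}\frac{\phi_A(Y_A)^2}{\Psi(A)\prod_{x\in A}\zeta_x}.
\]
By (Q2),
\[
\bQ[B'\,|\,\sigma,X]=\sum_{A\subset\sigma\cap\cE}\frac{\|\phi_A\|^2}{q^{|A|}\Psi(A)}.
\]
Averaging over $\sigma$ given $X$ removes the factor $1/\Psi(A)$. By (Q1), $\bQ(A\subset\cE)\le q^{|A|}$. Thus $\bQ[B']\le1$, and Lemma~\ref{lem:plant} gives $\bP[\log U_\phi]\le K/3$.

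By \eqref{eq:shearer}, the law of $(\sigma,M,Y_M)$ under $\bP$ has relative entropy at most $H(\bar\pi|\mu)+K/3$ with respect to $\hat\mu$. Using \eqref{eq:DV} and \eqref{eq:identity}, we get
\begin{equation}\label{eq:dualmarks}
\log\hat\mu[1/U_\phi]\ge-H(\bar\pi|\mu)-\tfrac23K\ge\bbE\log Z_\beta\qquad\text{for all }\phi\in\mathcal K .
\end{equation}

\subsubsection*{Step 2: minimax}
Let $\hat f$ range over the convex cone of bounded non-negative functions of $(\sigma,M,Y_M)$ that vanish when $\max_{x\in M}Y_x$ is large enough. Let $r_A$ be the density, with respect to $\vartheta_+^{\otimes A}$, of the image of $\Ind_{\{A\subset M\}}\hat f^2\hat\mu$ under $Y_A$. Then $r=(r_A)$ is a bounded non-negative element of $\mathcal H$, and $\hat\mu[\hat f^2U_\phi]=\langle r,\phi\rangle$.

The quantity $\hat\mu[2\hat f-\hat f^2U_\phi]$ is concave in $\hat f$, and its supremum over $\hat f$ is $\hat\mu[1/U_\phi]$. It is affine and weakly continuous in $\phi$, and $\mathcal K$ is convex and weakly compact. Under these conditions, the minimax theorem \cite{Fan53} allows us to exchange the infimum and the supremum:
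\begin{equation}\label{eq:minimax}
\inf_{\phi\in\mathcal K}\hat\mu[1/U_\phi]=\sup_{\hat f}\big\{2\hat\mu[\hat f]-\|r\|\big\}=\sup_{\hat f}\frac{\hat\mu[\hat f]^2}{\|r\|}.
\end{equation}

\subsubsection*{Step 3: back to the original disorder}
Let $\mathsf p$ be the law of $\omega$. For $y>0$, the signed measure
\[
\Delta_y(\dd v)=\tfrac m2\,\delta_y(\dd v)-\tfrac12\,v_-\,\mathsf p(\dd v)
\]
has mass zero, and $\mathsf p+\Delta_y$ is a probability measure. We extend $\hat\mu$ by a new environment $\tilde\omega$, whose coordinates are conditionally independent. The variable $\tilde\omega_x$ has law $\mathsf p+\Delta_{Y_x}$ if $x\in M$, and law $\mathsf p$ otherwise. Given only $\sigma$, its law at a site $x\in\sigma$ is
\[
\mathsf p(\dd v)+\int\Delta_y(\dd v)\,ty\,\vartheta(\dd y)=(1+\tilde\beta v)\,\mathsf p(\dd v),\qquad\tilde\beta=\frac{tm}2=\frac{m\beta}{12}.
\]
Define $f_\sigma(\tilde\omega)\ge0$ by letting its square be the conditional expectation of $\hat f^2$ given $(\sigma,\tilde\omega)$. Then $f$ is local, and $\bbE[Z_{\tilde\beta}(f)]\ge\hat\mu[\hat f]$ by Jensen's inequality.

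Moreover, $Z_{\tilde\beta}(f^2)$ is the density, with respect to $\bbP$, of the image of $\hat f^2\hat\mu$ under $\tilde\omega$. Expanding the product of the measures $\mathsf p+\Delta_{Y_x}$, we find
\[
Z_{\tilde\beta}(f^2)=\sum_A(\mathcal T^{\otimes A}r_A)\big((\omega_x)_{x\in A}\big),
\qquad
(\mathcal Tk)(v):=\frac m2\,k(v)\Ind_{\{v>0\}}-\frac{v_-}2\int k\,\dd\vartheta_+ .
\]
The operator $\mathcal T$ is a contraction from $L^2(\vartheta_+)$ to the centered functions of $L^2(\mathsf p)$. The terms of the sum are therefore orthogonal, and $\|Z_{\tilde\beta}(f^2)\|_2\le\|r\|$. So \eqref{eq:minimax} is at most $\Capa^\omega(\mu,\tilde\beta)$, and \eqref{eq:dualmarks} concludes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:infinite}}
We prove two implications, for any $p\in(1,2]$.

\subsubsection*{If $\bbE|\omega|^p<\infty$ and $(\ast_p)$ holds, disorder is irrelevant}
The measure $\pi\wedge\mu$ is non-zero. By Lemma~\ref{lem:Lp}, its partition functions form a martingale that is bounded in $L^p$ for small $\beta$. Its limit has mean $|\pi\wedge\mu|>0$, and is at most $\lim_nZ_{\beta,n}$.

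\subsubsection*{If $\kappa_p>0$ and disorder is irrelevant, $(\ast_p)$ holds}
By Fatou's lemma, $\liminf_n\|Z_{\beta,n}\|_{1/2}>0$ for some $\beta>0$. By Lemma~\ref{lem:rev}, $\bbE\log Z_{\beta/2,n}$ is bounded below. Theorem~\ref{thm:main}-(ii) then provides $a,\beta'>0$ and functions $f_n\ge0$ of $\sigma\cap\Omega_n$ such that
\[
\int f_n\,\dd\mu\ge a,\qquad\sum_{A\subset\Omega_n}(\beta')^{p|A|}\Big(\int\Ind_{\{A\subset\sigma\}}f_n^2\,\dd\mu\Big)^p\le1 .
\]
The term $A=\emptyset$ shows that $(f_n)$ is bounded in $L^2(\mu)$. Let $f$ be a weak limit point, so that $\int f\,\dd\mu\ge a$. Weak lower semicontinuity of each integral and Fatou's lemma give $\|f^2\mu\|_{p,\beta'}\le1$. Normalizing $f^2\mu$ yields $(\ast_p)$.

\medskip
Part (i) follows by taking $p=2$ and using \eqref{eq:replica}. In part (ii), the first implication applies to every $p<\gamma$ and the second to every $p\in(\gamma,2]$. \qed

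\section{Proofs for the applications}\label{sec:proofappli}

\subsection{Proof of Theorem~\ref{thm:exponents}}
Note that $d\nu>\gamma'$ is equivalent to $\lambda\gamma>d$. We start with a lower bound that is valid for any disorder law with a finite $p$-th moment.

We may restrict the maximum in (H2) to forests with edges of length at most $\xi$, since deleting a longer edge increases the weight. Put
\[
S=\sum_{0<|x|\le\xi}|x|^{-\lambda p},\qquad z=C_1\beta^p\,\bbE|\omega|^p,
\]
where $C_1$ is a large constant depending only on $p$ and on (H2). Let $C$ be as in Theorem~\ref{thm:main}-(i). We bound the maximum over forests by the sum, and use that there are $j^{j-1}$ rooted trees on $j$ labeled vertices. This gives
\[
\frac{\|\mu_{L,h}\|^p_{p,C\beta}}{|\mu_{L,h}|^p}\le e^{o(L^d)}\exp\Big(L^d\xi^{-\lambda p}\sum_{j\ge1}\frac{j^{j-1}}{j!}z^jS^{j-1}\Big).
\]
Taking $f=1$ in \eqref{eq:cap}, we deduce from Theorem~\ref{thm:main}-(i) that
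\begin{equation}\label{eq:forest}
zS\le\frac1{2e}\quad\Longrightarrow\quad\tF(\beta,h)\ge\tF(0,h)-2e\,z\,\xi^{-\lambda p}.
\end{equation}

\subsubsection*{Proof of (i)}
Choose $p<\gamma$ with $\lambda p>d$, or $p=2$ if the variance is finite. Then $S$ is bounded uniformly in $h$, so \eqref{eq:forest} applies for small $\beta$. The error term is $o(\xi^{-d})$. We conclude by (H1) and the annealed bound $\tF(\beta,h)\le\tF(0,h)$.

\subsubsection*{Proof of the upper bound in (ii)}
We use Theorem~\ref{thm:main}-(ii) and Proposition~\ref{prop:dual}, with $p=\gamma$ and
\[
\varphi(A)=a^{|A|}(1+a^{\gamma'})^{-L^d/\gamma'},\qquad\text{where }c\beta a=e^h-1 .
\]
The potential is $e^{h|\sigma|}(1+a^{\gamma'})^{-L^d/\gamma'}$. Hence $\tF(\beta,h)\le\tF(0,0)+a^{\gamma'}\le C(h/\beta)^{\gamma'}$. It remains to divide by $\tF(0,h)\asymp h^{d\nu}$.

\subsubsection*{Proof of the lower bound in (ii)}
Set $\gep=\beta^\gamma\xi^{d-\lambda\gamma}=(\beta^\theta/h)^{\gamma/\theta}$. By (H1), it is enough to show that $\tF(\beta,2h)\ge\frac12\tF(0,h)$ when $\gep$ is small. If the variance is finite, this follows from \eqref{eq:forest} with $p=2$.

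Otherwise choose $p\in(\gamma,2]$ with $\lambda p<d$, and truncate the disorder at the level $V=\xi^\lambda/\beta$. With $\delta=\bbE[(\omega-V)_+]$, we have
\[
1+\beta\omega\ge(1-\beta\delta)(1+\beta\check\omega),\qquad\check\omega:=\frac{\min(\omega,V)+\delta}{1-\beta\delta}.
\]
Here $\beta\delta\le C\beta V^{1-\gamma}=C\gep h$, so that $1-\beta\delta\ge e^{-h}$. Thus $\tF(\beta,2h)$ is at least the free energy at $(\beta,h)$ in the environment $\check\omega$.

This environment is centered, is bounded below by $-1$, and satisfies $\bbE|\check\omega|^p\le CV^{p-\gamma}$. Since $S\le C\xi^{d-\lambda p}$, we get $zS\le C\gep$ and $z\xi^{-\lambda p}\le C\gep\xi^{-d}$. We conclude by \eqref{eq:forest} and (H1). \qed

\subsection{Proof of Theorem~\ref{thm:connected}}
Here $p'=d$. By Theorem~\ref{thm:main}-(ii) and Proposition~\ref{prop:dual}, we only need a test function whose potential is large on every connected set.

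Let $\ell\ge4$ be even. Tile $\bbZ^d$ by the cubes $D_i=\ell i+\{0,\dots,\ell-1\}^d$, and let $D_i^+$ be the union of $D_i$ and its neighbors. Define
\[
\varphi_i(\{x,y\})=\frac1{\ell\,(\log\ell)^{1/d}\,|x-y|}\qquad\text{for distinct }x,y\in D_i^+,
\]
and $\varphi_i=0$ on all other sets. Its $d$-norm is at most a constant $C_1\ge1$ that depends only on $d$.

Suppose that $n>(3\ell)^d$ and that $\sigma$ meets $D_i$. Since $\sigma$ is connected and leaves $D_i^+$, it has a point at each distance $1,\dots,\ell/2$ from $D_i$. For each of these points $x$, it also has a point at each distance $1,\dots,\ell/2$ from $x$, and all these points lie in $D_i^+$. Consequently,
\[
U^{c\beta}_{\varphi_i}(\sigma)\ge(c\beta)^2\,\frac{\log(\ell/2)}{4(\log\ell)^{1/d}}\ge c'\beta^2(\log\ell)^{1/p}=:\Gamma .
\]

For a finite connected set $I\subset\bbZ^d$ containing $0$, choose $J(I)\subset I$ inside a single class modulo $3$, with $|J(I)|\ge3^{-d}|I|$. The cubes $D_i^+$ with $i\in J(I)$ are disjoint. Define $\varphi_I(A)=\prod_{i\in J(I)}\varphi_i(A\cap D_i^+)$ if $A$ lies in their union, and $\varphi_I(A)=0$ otherwise. There are at most $C_2^k$ sets $I$ of size $k$. By the triangle inequality,
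\[
\varphi=\sum_I(2C_1C_2)^{-|I|}\varphi_I
\]
is a test function, and it remains one when restricted to subsets of $\Omega=\{|x|\le n\}$.

Let $I$ index the cubes met by $\sigma$, so that $|I|\ge n\ell^{-d}$. Choose $\log\ell$ of order $C_3\beta^{-2p}$, with $C_3$ so large that $\Gamma\ge(2eC_1C_2)^{3^d}$. Then
\[
U^{c\beta}_\varphi(\sigma)\ge(2C_1C_2)^{-|I|}\,\Gamma^{|J(I)|}\ge e^{|I|}\ge\exp(n\ell^{-d}),
\]
which proves the theorem. \qed

\subsection{Proof of Proposition~\ref{prop:positive}}
Write $Z_{\delta,\beta}$ for the discrete partition function, which has mean one. The assumptions also hold at intensity $2\beta_\delta$. The moment bound in \cite[Theorem~2.5]{Gom26} then gives $\limsup_{\delta\downarrow0}\|Z_{\delta,2\beta_\delta}\|_p<\infty$ for $p\in(1,\gamma)$.

By H\"older's inequality, $\|Z_{\delta,2\beta_\delta}\|_{1/2}$ stays away from zero. By Lemma~\ref{lem:rev}, $\bbE\log Z_{\delta,\beta_\delta}$ is bounded below. Since $\bbE\log_+Z_{\delta,\beta_\delta}\le1$, we obtain $\bbP(Z_{\delta,\beta_\delta}\le u)\le C/\log(1/u)$ for $u\in(0,1)$, uniformly in small $\delta$. The limit in law therefore has no atom at zero. \qed

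\section{Proof for Gaussian disorder}\label{sec:gauss}

Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality \cite{Ehr83} states that $D\mapsto\Phi^{-1}(\bbP(g\in D))$ is concave under Minkowski combinations of convex sets. Apply it to the sublevel sets of a convex function $F:\bbR^n\to\bbR$. It shows that $F(g)$ has the law of $\chi(g_1)$ for some convex non-decreasing $\chi:\bbR\to\bbR$. Paouris and Valettas \cite{PV18} used the inequality in this way to bound lower deviations.

\begin{lemma}\label{lem:ehrhard}
Let $F:\bbR^n\to\bbR$ be convex with $\bbE[e^{F(g)}]=1$, and let $-a$ be the median of $F(g)$. Assume that $a\ge2$, and that $k\ge0$ satisfies
\[
\bbE\big[e^{F(g)}\Ind_{\{F(g)>k\}}\big]\le\tfrac1{10}.
\]
Then $k\ge a-1+\sqrt{2a-1}$.
\end{lemma}

\begin{proof}
We have $\chi(0)=-a$. The function $\chi$ is not constant, so there is a unique $u>0$ with $\chi(u)=k$. Put $v=(k+a)/u$. By convexity, $\chi(y)\le-a+vy$ on $[0,u]$, and $\chi(y)\ge-a+vy$ on $[u,\infty)$. With $I=e^{v^2/2-a}$, Gaussian integration gives
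\[
\tfrac9{10}\le\tfrac12e^{-a}+I\,\Phi(u-v),\qquad I\,\Phi(v-u)\le\tfrac1{10}.
\]
The first inequality gives $I\ge\frac45$, hence $v^2\ge2a-1$. The second then gives $\Phi(v-u)\le\frac18$, hence $u\ge v+1$. Therefore
\[
k+a=uv\ge v^2+v\ge2a-1+\sqrt{2a-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kahane}]
Let $x$ have law $\mu$, independently of $g$. The function $Z_n$ is the density of the first $n$ coordinates of $x+g$ with respect to those of $g$. By uniform integrability, the law of $x+g$ is absolutely continuous with respect to that of $g$. Since $\sup_nZ_n(g)<\infty$ a.s., the sets
\[
S_L=\big\{x:\ \bbP\big(\sup\nolimits_nZ_n(x+g)\le L\big)\ge\tfrac9{10}\big\},\qquad L=1,2,\dots,
\]
increase to a set of full $\mu$-measure.

Fix $n$, $L$, $x\in S_L$ and $s\ge8$, and let $D=\{x'\in S_L:\langle x,x'\rangle_n\ge s\}$. We claim that
\begin{equation}\label{eq:tail}
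\mu(D)\le2L\exp\big(-\tfrac s2-\tfrac14\sqrt s\,\big).
\end{equation}
Assume that $\mu(D)>0$, and set $k=\log(L/\mu(D))\ge0$. Let $e^F$ be the function $Z_n$ built from $\mu(\,\cdot\,|D)$. Then $F$ is convex and $\mu(D)e^F\le Z_n$. Since $D\subset S_L$,
\[
\bbE\big[e^{F(g)}\Ind_{\{F(g)>k\}}\big]=\int\bbP\big(F(x'+g)>k\big)\,\mu(\dd x'|D)\le\tfrac1{10}.
\]
Let $-a$ be the median of $F(g)$. By the definition of $D$,
\[
Z_n(x+g)\ge e^s\mu(D)e^{F(g)}.
\]
The events $\{Z_n(x+g)\le L\}$ and $\{F(g)\ge-a\}$ have probabilities at least $\frac9{10}$ and $\frac12$, so they intersect. Hence $s\le k+a$.

If $a\le s/4$, this gives $k\ge3s/4$. Otherwise $a\ge2$, and Lemma~\ref{lem:ehrhard} gives
\[
2k\ge k+a-1+\sqrt{2a-1}\ge s-1+\tfrac12\sqrt s .
\]
In both cases \eqref{eq:tail} follows.

Integrating \eqref{eq:tail}, we get $\int_{S_L}e^{\langle x,x'\rangle_n/2}\mu(\dd x')\le CL$ for all $n$ and all $x\in S_L$, with a universal constant $C$. The sets $S_L$ are nested, so \eqref{eq:kahane} holds for $\pi$ proportional to $\sum_L2^{-L}\Ind_{S_L}\,\mu$.

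For optimality, let $x=\beta\Ind_\sigma$, where $\sigma$ is the set of edges of a uniform ray in the binary tree. The martingale is uniformly integrable for $\beta^2<2\log2$ \cite{KP76}. Under any probability measure $\pi$, two independent rays share their first $j$ edges with probability at least $2^{-j}$, by Cauchy--Schwarz. Thus \eqref{eq:kahane} with a constant $\theta$ in place of $\frac12$ forces $\theta\beta^2\le\log2$. Letting $\beta^2\uparrow2\log2$ gives $\theta\le\frac12$.
\end{proof}

\begin{thebibliography}{MNSZ22}

\bibitem[ABDL10]{ABDL10} L.~Addario-Berry, N.~Broutin, L.~Devroye and G.~Lugosi, \emph{On combinatorial testing problems}, Ann. Statist. 38 (2010).

\bibitem[Ale08]{Ale08} K.~S.~Alexander, \emph{The effect of disorder on polymer depinning transitions}, Comm. Math. Phys. 279 (2008).

\bibitem[BPP98]{BPP98} I.~Benjamini, R.~Pemantle and Y.~Peres, \emph{Unpredictable paths and percolation}, Ann. Probab. 26 (1998).

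\bibitem[BP13]{BP13} N.~Berger and Y.~Peres, \emph{Detecting the trail of a random walker in a random scenery}, Electron. J. Probab. 18 (2013).

\bibitem[BCT25]{BCT25} Q.~Berger, F.~Caravenna and N.~Turchi, \emph{Strong disorder for Stochastic Heat Flow and 2D directed polymers}, arXiv:2508.02478.

\bibitem[BL18]{BL18} Q.~Berger and H.~Lacoin, \emph{Pinning on a defect line: characterization of marginal disorder relevance and sharp asymptotics for the critical point shift}, J. Inst. Math. Jussieu 17 (2018).

\bibitem[BN26]{BN26} Q.~Berger and S.~Nakajima, \emph{Sharp behavior of the free energy for the two-dimensional directed polymer model}, arXiv:2605.30707.

\bibitem[Bir04]{Bir04} M.~Birkner, \emph{A condition for weak disorder for directed polymers in random environment}, Electron. Commun. Probab. 9 (2004).

\bibitem[Bol89]{Bol89} E.~Bolthausen, \emph{A note on the diffusion of directed polymers in a random environment}, Comm. Math. Phys. 123 (1989).

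\bibitem[CSZ17]{CSZ17} F.~Caravenna, R.~Sun and N.~Zygouras, \emph{Polynomial chaos and scaling limits of disordered systems}, J. Eur. Math. Soc. 19 (2017).

\bibitem[DGLT09]{DGLT09} B.~Derrida, G.~Giacomin, H.~Lacoin and F.~L.~Toninelli, \emph{Fractional moment bounds and disorder relevance for pinning models}, Comm. Math. Phys. 287 (2009).

\bibitem[Ehr83]{Ehr83} A.~Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983).

\bibitem[Fan53]{Fan53} K.~Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953).

\bibitem[GLT10]{GLT10} G.~Giacomin, H.~Lacoin and F.~L.~Toninelli, \emph{Marginal relevance of disorder for pinning models}, Comm. Pure Appl. Math. 63 (2010).

\bibitem[Gom26]{Gom26} G.~Gomez, \emph{Disordered systems and (subcritical) polynomial chaos with heavy-tail disorder}, arXiv:2602.04429.

\bibitem[Har74]{Har74} A.~B.~Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C 7 (1974).

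\bibitem[Kah85]{Kah85} J.-P.~Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem[KP76]{KP76} J.-P.~Kahane and J.~Peyri\`ere, \emph{Sur certaines martingales de Benoit Mandelbrot}, Adv. Math. 22 (1976).

\bibitem[Lac10]{Lac10} H.~Lacoin, \emph{New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$}, Comm. Math. Phys. 294 (2010).

\bibitem[Lac14]{Lac14} H.~Lacoin, \emph{Non-coincidence of quenched and annealed connective constants on the supercritical planar percolation cluster}, Probab. Theory Related Fields 159 (2014).

\bibitem[Lac17]{Lac17} H.~Lacoin, \emph{Marginal relevance for the $\gamma$-stable pinning model}, arXiv:1612.02389.

\bibitem[LS17]{LS17} H.~Lacoin and J.~Sohier, \emph{Disorder relevance without Harris criterion: the case of pinning model with $\gamma$-stable environment}, Electron. J. Probab. 22 (2017).

\bibitem[Lyo92]{Lyo92} R.~Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. 20 (1992).

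\bibitem[MNSZ22]{MNSZ22} E.~Mossel, J.~Niles-Weed, N.~Sun and I.~Zadik, \emph{A second moment proof of the spread lemma}, preprint (2022).

\bibitem[MOS13]{MOS13} E.~Mossel, K.~Oleszkiewicz and A.~Sen, \emph{On reverse hypercontractivity}, Geom. Funct. Anal. 23 (2013).

\bibitem[PV18]{PV18} G.~Paouris and P.~Valettas, \emph{A Gaussian small deviation inequality for convex functions}, Ann. Probab. 46 (2018).

\bibitem[RW86]{RW86} J.~Rosi\'nski and W.~A.~Woyczy\'nski, \emph{On It\^o stochastic integration with respect to $p$-stable motion: inner clock, integrability of sample paths, double and multiple integrals}, Ann. Probab. 14 (1986).

\bibitem[Sha16]{Sha16} A.~Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. 270 (2016).

\bibitem[Ton08]{Ton08} F.~L.~Toninelli, \emph{A replica-coupling approach to disordered pinning models}, Comm. Math. Phys. 280 (2008).

\bibitem[Viv21]{Viv21} R.~Viveros, \emph{Directed polymer in $\gamma$-stable random environments}, Ann. Inst. Henri Poincar\'e Probab. Stat. 57 (2021).

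\end{thebibliography}

\end{document}
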